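\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[An Elementary Bound for the Finite Boolean Hindman Theorem]{A Short Proof of an Elementary Bound for the Finite Boolean Hindman Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $r$-coloring of $\F^n$ is constant on the non-zero vectors of some $k$-dimensional subspace once $n\geq 2^{2^{r^{8^{k+2}}}}$. The earlier bounds for this finite form of Hindman's Theorem were towers whose height grows with $k$ and $r$. The main step is a local inverse theorem, with polynomial bounds, for all the Gowers norms on $\F^n$.
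\end{abstract}

\maketitle

\section{Introduction}

The finite subsets of $\mathbb{N}$ form a vector space over $\F$ under symmetric difference. In this space Hindman's Theorem \cite{hindman} reads as follows.

\begin{theorem}\label{hindman}
For every finite coloring of $\mathcal{P}_{fin}(\mathbb{N})$ there is an infinite subspace whose non-zero elements all have the same color.
\end{theorem}

Every infinite subspace contains infinitely many pairwise disjoint sets, so this is equivalent to the Finite Unions Theorem. Its finite form says that there is a least number $R(k,r)$ such that, for $n\geq R(k,r)$, every $r$-coloring of $\F^n$ is constant on the non-zero elements of some $k$-dimensional subspace. This is also the first case of the Graham--Leeb--Rothschild theorem \cite{glr}, and the $R(k,r)$ are known as vector space Ramsey numbers.

The combinatorial proofs of both forms repeat a single step. One passes to a smaller structure on which adding a suitable element does not change the color, and then starts again inside that structure. Towsner \cite{towsner} isolated this step in his half-match and full-match lemmas. In the infinite theorem each round costs a few Turing jumps, and this accounts for the upper bound $\mathbf{ACA_0^+}$ of Blass, Hirst, and Simpson \cite{bhs}. Their lower bound is $\mathbf{ACA_0}$, and the question behind \cite{towsner}, and behind later work such as \cite{liupatey}, is whether the cost of the rounds really has to accumulate.

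In the finite theorem each round costs an exponential. Taylor's bound for disjoint unions \cite{taylor} shows that $R(k,r)$ is at most a tower of height $O(kr)$. Frederickson and Yepremyan \cite{fy} lowered the height, and Hunter and Pohoata \cite{hp} gave a polynomial bound for the off-diagonal problem in which one of two colors is only asked for a plane. To our knowledge, every previous bound for $R(k,2)$ is a tower whose height grows with $k$. We show that here the cost does not have to accumulate.

\begin{theorem}\label{main}
For all $k\geq 1$ and $r\geq 2$,
\[R(k,r)\leq 2^{2^{r^{8^{k+2}}}}.\]
\end{theorem}

Thus $R$ is an elementary function. For fixed $k$ it is at most doubly exponential in a power of $r$.

We replace exact matching by matching with positive probability, which can be arranged after only a polynomial loss of dimension. This rests on the following theorem, in which $\|\cdot\|_{U^k}$ is the Gowers norm and $\E$ denotes an average.

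\begin{theorem}\label{inverse}
Let $k,m\geq 1$, let $0<\epsilon\leq 1/2$, and let $n\geq (m/\epsilon)^{2^{2k^2}}$. For every $f:\F^n\rightarrow[-1,1]$ there is a partition $\mathcal{C}$ of $\F^n$ into affine subspaces of dimension $m$ such that
\[\E_{C\in\mathcal{C}}\Big(\E_{t\in C}f(t)\Big)^2\geq \|f\|_{U^k}^{2^k}-(k-1)\epsilon.\]
\end{theorem}

The passage from Theorem \ref{inverse} to Theorem \ref{main} follows the method of Sanders \cite{sanders}, which was found independently for Brauer's configuration by Chapman and Prendiville \cite{cp}. One keeps track of the largest density of each color on a translate of the current structure. Those papers treat the integers, where Gowers's local inverse theorem \cite{gowers} is available, and obtain bounds doubly exponential in a power of the number of colors.

The new ingredient is Theorem \ref{inverse}, an analogue of Gowers's theorem for $\F^n$. The global inverse theorem of Tao and Ziegler \cite{tz} comes without bounds, and the quantitative versions known to us, such as \cite{gm}, do not supply bounds in characteristic $2$ with the uniformity in $k$ that we need. Our proof uses no inverse theorem and no form of Freiman's theorem. It builds a subspace one vector at a time, as one does to find a subspace on which a polynomial is constant (see \cite{ct}). The next vector is supplied by a relative of Chang's lemma \cite{chang}, which we prove by the standard trace argument for the matrix Khintchine inequality (see \cite{tj}). After the proof we give some examples which show where a loss of dimension cannot be avoided.

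Our results concern the finite theorem only. They give no new bound on the logical strength of Theorem \ref{hindman}.

\section{A Short Proof of the Bound}

All vector spaces are finite and over $\F$, and $V\leq G$ means that $V$ is a subspace of $G$. For $x=(x_1,\ldots,x_k)\in G^k$ and $\omega\in\F^k$ we write $\omega\cdot x=\sum_i\omega_ix_i$.

\begin{definition}
For $f:G\rightarrow\mathbb{R}$ and $x\in G^k$, let
\[\partial_xf(t):=\prod_{\omega\in\F^k}f(t+\omega\cdot x),\qquad D_f(x):=\E_{t\in G}\partial_xf(t).\]
When $k=0$ this means $\partial_xf=f$. For $k\geq1$ and $V\leq G$, let
\[U_k(f,V):=\E_{x\in V^k}D_f(x),\qquad U_k(f):=U_k(f,G),\qquad \|f\|_{U^k}:=U_k(f)^{1/2^k}.\]
\end{definition}

A function on a coset of $V$ is regarded as a function on $V$ by choosing an origin, and $U_k$ does not depend on the choice. We use two standard facts (see \cite[Section 11.1]{tv}). First, $\|\cdot\|_{U^k}$ is a seminorm, and $|\E f|=\|f\|_{U^1}\leq\|f\|_{U^2}\leq\cdots$. Second, any real functions $f_\omega$ on $G$ satisfy the Gowers--Cauchy--Schwarz inequality
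\[\Big|\E_{t\in G}\,\E_{x\in G^k}\prod_{\omega\in\F^k}f_\omega(t+\omega\cdot x)\Big|\leq\prod_{\omega\in\F^k}\|f_\omega\|_{U^k}.\]

\begin{lemma}\label{basic}
Let $f:G\rightarrow\mathbb{R}$, $k\geq 1$, and $V\leq G$.
\begin{enumerate}
\item $D_f(Mx)=D_f(x)$ for all $x\in G^k$ and $M\in GL_k(\F)$.
\item $U_{k+1}(f)=\E_{x\in G^k}D_f(x)^2$.
\item $U_k(f,V)$ is the average of $U_k(f|_C)$ over the cosets $C$ of $V$.
\item $|\E_{h\in V^k}D_f(a+h)|\leq U_k(f,V)$ for all $a\in G^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $x$ by $Mx$ permutes the factors of $\partial_xf(t)$, which gives (1). For (2), note that $D_f(x,y)=\E_t\partial_xf(t)\,\partial_xf(t+y)$ and average over $y$. Part (3) follows by splitting the average over $t$ into cosets.

For (4), let $f_\omega(t):=f(t+\omega\cdot a)$. Applying the Gowers--Cauchy--Schwarz inequality on each coset $C$ of $V$, and then H\"older's inequality, bounds the left side by
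\[\E_C\prod_\omega\|f_\omega|_C\|_{U^k}\leq\prod_\omega\Big(\E_CU_k(f_\omega|_C)\Big)^{1/2^k}.\]
Translation permutes the cosets, so by (3) each average on the right is $U_k(f,V)$.
\end{proof}

The invariance in (1) is special to $\F$. It will let us assume that a new vector occurs in only one coordinate of $x$.

Let $\widehat{G}$ be the space of homomorphisms $\gamma:G\rightarrow\{1,-1\}$. For $g:G\rightarrow[-1,1]$ we write $\widehat{g}(\gamma):=\E_tg(t)\gamma(t)$ and
\[\Spec_\rho(g):=\{\gamma\in\widehat{G}\mid |\widehat{g}(\gamma)|\geq\rho\}.\]
By Parseval's identity $\sum_\gamma\widehat{g}(\gamma)^2\leq 1$, so $\Spec_\rho(g)$ has at most $\rho^{-2}$ elements. The next two lemmas say that the spectra of the exponentially many derivatives of a function along a subspace mostly lie in one space of polynomial dimension. In both, $d$ is a positive integer and $0<\rho\leq 1$.

\begin{lemma}\label{onevariable}
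If $g:G\rightarrow[-1,1]$ and $V\leq G$ has dimension at most $d$, then $\bigcup_{h\in V}\Spec_\rho(\partial_hg)$ spans a space of dimension at most $2d/\rho^2$.
\end{lemma}
\begin{proof}
Let $\gamma_1,\ldots,\gamma_L$ be linearly independent elements of the union. Choose $h_l\in V$ and $s_l\in\{1,-1\}$ with
\[s_l\E_{t\in G}g(t)g(t+h_l)\gamma_l(t)\geq\rho.\]
Substituting $t+h_l$ for $t$ multiplies the left side by $\gamma_l(h_l)$, so $\gamma_l(h_l)=1$. Give $\mathbb{R}^V$ the inner product $\langle\phi,\psi\rangle=\E_{v}\phi(v)\psi(v)$, and define
\[(Q_l\phi)(v):=s_l\gamma_l(v)\phi(v+h_l).\]
Each $Q_l$ is orthogonal, and it is symmetric because $\gamma_l(h_l)=1$. For $t\in G$, let $g_t(v):=g(t+v)$ and $A_t:=\sum_l\gamma_l(t)Q_l$. Since $\langle g_t,g_t\rangle\leq 1$,
\[\rho L\leq\E_t\langle g_t,A_tg_t\rangle\leq\E_t\|A_t\|,\]
where $\|A_t\|$ is the operator norm.

The $\gamma_l$ are linearly independent, so $\gamma_1(t),\ldots,\gamma_L(t)$ are independent uniform signs when $t$ is uniform in $G$. Hence, when we expand $\E_t\operatorname{tr}A_t^{2d}$, only those words $Q_{l_1}\cdots Q_{l_{2d}}$ survive in which every index occurs an even number of times. By pairing off positions with equal indices, there are at most $1\cdot3\cdots(2d-1)\cdot L^d\leq(dL)^d$ such words. Each is an orthogonal operator on a space of dimension at most $2^d$, so it has trace at most $2^d$. As $A_t$ is symmetric,
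\[(\rho L)^{2d}\leq\E_t\|A_t\|^{2d}\leq\E_t\operatorname{tr}A_t^{2d}\leq(2dL)^d.\]
Therefore $L\leq 2d/\rho^2$.
\end{proof}

\begin{lemma}\label{manyvariables}
Let $f:G\rightarrow[-1,1]$, let $V\leq G$ have dimension at most $d$, and let $K:=2d/\rho^2$. For every $j\geq 0$ and $0<\eta\leq 1$ there is a $\Gamma\leq\widehat{G}$ with
\[\dim\Gamma\leq K(4K/\eta)^{2^j-1}\]
such that $\Spec_\rho(\partial_hf)\subseteq\Gamma$ for all but at most an $\eta$ fraction of the $h\in V^j$.
\end{lemma}
\begin{proof}
We use induction on $j$, for all $f$ and $\eta$ at once. When $j=0$, let $\Gamma$ be the span of $\Spec_\rho(f)$.

Suppose $j\geq 1$, and let $L:=\lfloor 2K/\eta\rfloor$. For $v\in V$ and $h\in V^{j-1}$, let $S_h(v)$ be the span of $\Spec_\rho(\partial_{(h,v)}f)$. Fix $h$. By Lemma \ref{onevariable} applied to $\partial_hf$, all the spaces $S_h(v)$ lie in one space of dimension at most $K$. So, given any $v_0,\ldots,v_L\in V$, there are at most $K$ indices $l$ for which $S_h(v_l)$ is not contained in $\sum_{l'\neq l}S_h(v_{l'})$. Indeed, choosing a witnessing vector for each such index gives a linearly independent set. By symmetry, when $v_0,\ldots,v_L$ are uniform and independent, the inclusion
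\begin{equation}\label{sample}
S_h(v_0)\subseteq S_h(v_1)+\cdots+S_h(v_L)
\end{equation}
fails with probability at most $K/(L+1)\leq\eta/2$. Averaging over $h$, we may fix $v_1,\ldots,v_L$ so that \eqref{sample} fails for at most an $\eta/2$ fraction of the pairs $(h,v_0)$.

For $1\leq l\leq L$, apply the inductive hypothesis to $\partial_{v_l}f$ with $\eta':=\eta/(2L)$, obtaining $\Gamma_l$. Let $\Gamma:=\sum_l\Gamma_l$. The right side of \eqref{sample} is contained in $\Gamma$ for all but an $L\eta'=\eta/2$ fraction of the $h$, so $\Gamma$ has the required property. Finally $L\leq 4K/\eta$ and $4K/\eta'\leq(4K/\eta)^2$, so
\[\dim\Gamma\leq(4K/\eta)\cdot K(4K/\eta)^{2^j-2}.\qedhere\]
\end{proof}

We now enlarge a subspace by one vector. Either an energy drops, or the new vector has almost no effect on $D_f$.

\begin{lemma}\label{onevector}
Let $f:G\rightarrow[-1,1]$ and $k\geq 1$. For $V\leq G$ write $P(V):=\E_{x\in V^k}D_f(x)^2$. Then $P(V+\langle w\rangle)\leq P(V)$ for all $w\in G$.

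Suppose moreover that $d$ is a positive integer, $0<\eta\leq1$, $\dim V\leq d$, and $\dim G>d+(8d/\eta^2)^{2^{k-1}}$. Then there is a $w\in G\setminus V$ such that, with $V^+:=V+\langle w\rangle$, either:
\begin{enumerate}
\item[(i)] $P(V^+)\leq P(V)-\eta/2$, or
\item[(ii)] $\E_{x\in(V^+)^k}\big(D_f(x)-D_f(\pi x)\big)^2\leq 12\eta$, where $\pi:V^+\rightarrow V$ is the projection with kernel $\langle w\rangle$, applied to each coordinate.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in V^{k-1}$, let $p_h(\gamma):=\widehat{\partial_hf}(\gamma)^2$. Then $\sum_\gamma p_h(\gamma)\leq 1$ and $D_f(h,y)=\sum_\gamma p_h(\gamma)\gamma(y)$. For $\chi\in\widehat{V}$ and $w\in G$, let
\[\nu_{h,\chi}(w):=\sum_{\gamma|_V=\chi}p_h(\gamma)\gamma(w).\]
Thus $|\nu_{h,\chi}(w)|\leq\nu_{h,\chi}(0)$, and for $y\in V$,
\begin{equation}\label{fourier}
D_f(h,y+w)=\sum_\chi\nu_{h,\chi}(w)\chi(y).
\end{equation}

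Fix $w\in G$. If $v\in V^k$ and $a\in\F^k$ are uniform and independent, then $x=(v_i+a_iw)_{i\leq k}$ is uniform in $(V+\langle w\rangle)^k$. If $a=0$ then $x=v$. If $a\neq 0$, choose $M\in GL_k(\F)$ with $Ma=(0,\ldots,0,1)$, and write $Mv=(h,y)$. For this fixed $a$, the pair $(h,y)$ is uniform in $V^{k-1}\times V$, and by Lemma \ref{basic}(1),
\[D_f(v)=D_f(h,y),\qquad D_f(x)=D_f(h,y+w).\]
So \eqref{fourier} and Parseval's identity on $V$ give
\begin{equation}\label{energy}
P(V)-P(V+\langle w\rangle)=(1-2^{-k})\E_h\sum_\chi\big(\nu_{h,\chi}(0)^2-\nu_{h,\chi}(w)^2\big)\geq 0,
\end{equation}
which is the first claim. When $w\notin V$ we have $\pi x=v$, so they also give
\begin{equation}\label{change}
\E_x\big(D_f(x)-D_f(\pi x)\big)^2=(1-2^{-k})\E_h\sum_\chi\big(\nu_{h,\chi}(0)-\nu_{h,\chi}(w)\big)^2.
\end{equation}

Let $\Delta_h$ be the sum of $p_h(\gamma)p_h(\gamma')$ over the ordered pairs $\gamma\neq\gamma'$ with $\gamma|_V=\gamma'|_V$, and let $\Delta:=\E_h\Delta_h$. Since $\E_{w\in G}\nu_{h,\chi}(w)^2=\sum_{\gamma|_V=\chi}p_h(\gamma)^2$, the average of \eqref{energy} over all $w\in G$ is $(1-2^{-k})\Delta\geq\Delta/2$. If $\Delta\geq\eta$ then some $w$ satisfies (i), and this $w$ cannot be in $V$.

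Suppose $\Delta<\eta$. Apply Lemma \ref{manyvariables} with $j=k-1$ and $\rho=\sqrt{\eta}$. Here $K\leq 4K/\eta=8d/\eta^2$, so $\dim\Gamma\leq(8d/\eta^2)^{2^{k-1}}$. The annihilator of $\Gamma$ in $G$ therefore has dimension greater than $d$, and we choose $w$ in the annihilator but not in $V$. We have
\[\nu_{h,\chi}(0)-\nu_{h,\chi}(w)=2\sum_{\gamma|_V=\chi,\ \gamma(w)=-1}p_h(\gamma).\]
If $\Spec_\rho(\partial_hf)\subseteq\Gamma$, then every $\gamma$ with $\gamma(w)=-1$ has $p_h(\gamma)<\eta$, so
\[\sum_\chi\big(\nu_{h,\chi}(0)-\nu_{h,\chi}(w)\big)^2\leq 4\sum_{\gamma(w)=-1}p_h(\gamma)^2+4\Delta_h\leq 4\eta+4\Delta_h.\]
For the remaining $h$, which form at most an $\eta$ fraction, the left side is at most $4$. So \eqref{change} is at most $4\eta+4\Delta+4\eta\leq 12\eta$.
\end{proof}

Repeating this step lowers the order of the norm by one.

\begin{lemma}\label{lower}
Let $k,m\geq 1$, $0<\epsilon\leq 1/2$, and $\dim G\geq(m/\epsilon)^{2^{k+4}}$. For every $f:G\rightarrow[-1,1]$ there is a $W\leq G$ of dimension $m$ with
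\[U_k(f,W)\geq U_{k+1}(f)^{1/2}-\epsilon.\]
\end{lemma}
\begin{proof}
Let $z:=m/\epsilon\geq 2$, $\eta:=1/(12z^2)$, and $d:=\lfloor 3m/\eta\rfloor$. Then $d\leq 36z^3\leq z^9$ and $8d/\eta^2\leq 41472z^7\leq z^{23}$. So $\dim G>d+(8d/\eta^2)^{2^{k-1}}$.

Starting from the zero subspace, apply Lemma \ref{onevector} repeatedly, and stop as soon as (ii) has held $m$ times in a row. The energy $P$ lies in $[0,1]$ and never increases, so (i) holds at most $2/\eta$ times. Hence at most $2m/\eta+m\leq 3m/\eta$ steps are taken. In particular the dimension never exceeds $d$, so the lemma always applies and the process does stop.

Let $V_0\leq V_1\leq\cdots\leq V_m$ be the last $m+1$ spaces, with $V_l=V_{l-1}\oplus\langle w_l\rangle$, and let $W:=\langle w_1,\ldots,w_m\rangle$. Let $\pi_l:V_m\rightarrow V_l$ be the projection with kernel $\langle w_{l+1},\ldots,w_m\rangle$. We work in $L^2(V_m^k)$, with the uniform probability measure. If $x$ is uniform in $V_m^k$ then $\pi_lx$ is uniform in $V_l^k$, so (ii) gives
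\[\|D_f\circ\pi_l-D_f\circ\pi_{l-1}\|_2\leq\sqrt{12\eta}=\epsilon/m.\]
Summing over $l$, we get $\|D_f-D_f\circ\pi_0\|_2\leq\epsilon$.

The function $D_f\circ\pi_0$ is constant on cosets of $W^k$. The closest such function to $D_f$ is $\overline{D}(a):=\E_{h\in W^k}D_f(a+h)$, so $\|D_f-\overline{D}\|_2\leq\epsilon$. Using Lemma \ref{basic}(4), and then the monotonicity of $P$,
\[U_k(f,W)\geq\|\overline{D}\|_2\geq P(V_m)^{1/2}-\epsilon\geq P(G)^{1/2}-\epsilon.\]
Finally, $P(G)=U_{k+1}(f)$ by Lemma \ref{basic}(2).
\end{proof}

From now on let $B_k:=2^{2k^2}$.

\begin{proof}[Proof of Theorem \ref{inverse}]
We use induction on $k$. When $k=1$, take the cosets of any $m$-dimensional subspace and apply the Cauchy--Schwarz inequality.

Assume the theorem for $k$. Let $z:=m/\epsilon$, $n\geq z^{B_{k+1}}$, and $m':=\lceil z^{B_k}\rceil$. Then $m'/\epsilon\leq z^{B_k+2}$, and
\[(B_k+2)2^{k+4}\leq 2^{2k^2+k+5}\leq B_{k+1}.\]
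So Lemma \ref{lower} gives a $W$ of dimension $m'$ with $U_k(f,W)\geq U_{k+1}(f)-\epsilon$, since $0\leq U_{k+1}(f)\leq 1$. Apply the inductive hypothesis on each coset of $W$, and let $\mathcal{C}$ be the union of the resulting partitions. By Lemma \ref{basic}(3),
\[\E_{C\in\mathcal{C}}\Big(\E_{t\in C}f(t)\Big)^2\geq U_k(f,W)-(k-1)\epsilon\geq U_{k+1}(f)-k\epsilon.\qedhere\]
\end{proof}

We turn to colorings. Fix $r\geq 2$.

\begin{definition}
Let $c:G\rightarrow[1,r]$. A tuple $x\in G^k$ \emph{has color} $i$ if $c(\omega\cdot x)=i$ for every non-zero $\omega\in\F^k$. An element $y$ \emph{matches} such a tuple if $c(y+\omega\cdot x)=i$ for every $\omega\in\F^k$, that is, if $(x,y)$ also has color $i$.

A subspace $V\leq G$ is \emph{$k$-rich in color $i$} if at least an $\alpha_k:=r^{-k}$ fraction of $V$ has color $i$, and at least a $\delta_k:=r^{-4^k}$ fraction of $V^k$ has color $i$.

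We write $\sigma_i(V)$ for the largest density of color $i$ on a coset of $V$ in $G$.
\end{definition}

If $W\leq V$ then each coset of $V$ is a union of cosets of $W$, so $\sigma_i(W)\geq\sigma_i(V)$. Let $\beta_k:=r^{-7\cdot 8^k}$. The next lemma plays the part that the full-match lemma plays in \cite{towsner}.

\begin{lemma}\label{match}
Let $c:G\rightarrow[1,r]$, $k\geq1$, and $m\geq 2$. Suppose that $V\leq G$ is $k$-rich in color $i$ and $\dim V\geq m^{2B_{k+1}/\beta_k}$. Then either:
\begin{itemize}
\item there is a $W\leq V$ of dimension $m$ with $\sigma_i(W)\geq\sigma_i(V)+\beta_k$, or
\item there is a $V^+$ with $V\leq V^+\leq G$ which is $(k+1)$-rich in color $i$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\beta=\beta_k$ and $\delta=\delta_k$. Let $t+V$ be a coset on which color $i$ has density $\alpha:=\sigma_i(V)$. Since $V$ is one of the cosets, $\alpha\geq\alpha_k$. Define $g:V\rightarrow\{0,1\}$ by $g(v)=1$ iff $c(t+v)=i$. Let $f:=g-\alpha$ and $\theta:=r^{-3\cdot4^k}$. All norms below are taken on $V$.

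Suppose first that $\|f\|_{U^{k+1}}\geq\theta$. Then $U_{k+1}(f)\geq r^{-6\cdot 8^k}\geq 4\beta$. Since $\beta^{-2}\leq 2^{1/\beta}$, we have $m/\beta^2\leq m^{2/\beta}$. So Theorem \ref{inverse} applies to $V$, with $k+1$ in place of $k$ and $\epsilon=\beta^2$. It gives a partition into affine subspaces $C$ of dimension $m$ with
\[\E_C\Big|\E_{v\in C}f(v)\Big|\geq\E_C\Big(\E_{v\in C}f(v)\Big)^2\geq 4\beta-k\beta^2\geq 2\beta.\]
As $f$ has mean zero, its mean on some $C$ is at least $\beta$. This $C$ is a coset of some $W\leq V$, and color $i$ has density at least $\alpha+\beta$ on $t+C$. So the first case holds.

Suppose now that $\|f\|_{U^{k+1}}<\theta$. Since $2\cdot4^k\geq 2k+4$, we have $\theta/\alpha\leq 2^{-k-4}\delta$. Regard $D_g$ as a random variable on $V^k$. Its mean is $U_k(g)\geq\alpha^{2^k}$. By Lemma \ref{basic}(2) and the triangle inequality, its second moment is
\[\|g\|_{U^{k+1}}^{2^{k+1}}\leq(\alpha+\theta)^{2^{k+1}}\leq\alpha^{2^{k+1}}e^{\delta/8}\leq\alpha^{2^{k+1}}(1+\delta/4).\]
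So its variance is at most $\alpha^{2^{k+1}}\delta/4$. Let $\mathcal{T}\subseteq V^k$ be the set of tuples of color $i$, and let $\tau\geq\delta$ be its density. By the Cauchy--Schwarz inequality,
\[\E_{x\in V^k}1_{\mathcal{T}}(x)D_g(x)\geq\tau\alpha^{2^k}-\tfrac12\sqrt{\tau\delta}\,\alpha^{2^k}\geq\tfrac12\delta\alpha_k^{2^k}.\]

For $x\in\mathcal{T}$, the number $D_g(x)$ is the fraction of the $y\in t+V$ which match $x$. So the left side is the fraction of $V^k\times(t+V)$ which has color $i$. Let $V^+:=V+\langle t\rangle$, in which $V$ has index at most $2$. The fraction of $(V^+)^{k+1}$ which has color $i$ is at least
\[2^{-k-2}\delta\alpha_k^{2^k}\geq r^{-(k+2)-4^k-k2^k}\geq\delta_{k+1},\]
and the fraction of $V^+$ which has color $i$ is at least $\alpha_k/2\geq\alpha_{k+1}$. So the second case holds.
\end{proof}

\begin{lemma}\label{rich}
Let $E_k:=2^{r^{8^{k+1}}}$. If $k\geq1$, $m\geq 2$, $\dim G\geq m^{E_k}$, and $c:G\rightarrow[1,r]$, then some $V\leq G$ of dimension at least $m$ is $k$-rich in some color.
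\end{lemma}
\begin{proof}
We use induction on $k$, for all $m$, $G$, and $c$ at once. When $k=1$, take $V=G$ and the most common color.

Assume the lemma for $k$, and define the integers
\[F:=2B_{k+1}E_k/\beta_k,\qquad T:=r/\beta_k.\]
Each of $2B_{k+1}$, $E_k$, and $1/\beta_k$ is at most $E_k$, so $\log_2F\leq 3r^{8^{k+1}}\leq r^{8^{k+1}+2}$. Hence $T\log_2F\leq r^{15\cdot8^k+3}\leq r^{8^{k+2}}$, that is, $F^T\leq E_{k+1}$.

Let $\dim G\geq m^{E_{k+1}}$, and suppose that no subspace of dimension at least $m$ is $(k+1)$-rich in any color. Let $n_j:=m^{F^j}$, and let
\[\Phi(W):=\sum_{i=1}^r\sigma_i(W)\leq r,\]
where cosets are always taken in $G$. We construct $G=W_T\geq W_{T-1}\geq\cdots\geq W_0$ with $\dim W_j\geq n_j$ and $\Phi(W_j)\geq\Phi(W_{j+1})+\beta_k$.

Given $W_{j+1}$, let $M:=n_j^{2B_{k+1}/\beta_k}$, so that $n_{j+1}=M^{E_k}$. The inductive hypothesis, applied to $W_{j+1}$, gives a $V\leq W_{j+1}$ of dimension at least $M$ which is $k$-rich in some color $i$. Apply Lemma \ref{match} to $V\leq G$, with $n_j$ in place of $m$. Since $M\geq m$, our assumption excludes the second case. So there is a $W_j\leq V$ of dimension $n_j$ with
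\[\sigma_i(W_j)\geq\sigma_i(V)+\beta_k\geq\sigma_i(W_{j+1})+\beta_k.\]
None of the other $\sigma_{i'}$ decreases, so $W_j$ is as required.

But $\Phi(G)=1$, so $\Phi(W_0)\geq 1+T\beta_k>r$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m:=E_k$. Then
\[m^{E_k}\leq 2^{E_k^2}\leq 2^{2^{r^{8^{k+2}}}}.\]
So if $n$ is at least this large, Lemma \ref{rich} gives a $V\leq\F^n$ of dimension at least $m$ which is $k$-rich in some color $i$. Less than a $2^{k-m}$ fraction of the tuples in $V^k$ are linearly dependent, and $2^{k-m}\leq\delta_k$ because $m\geq k+4^k\log_2r$. So some linearly independent $k$-tuple has color $i$, and its span is the required subspace.
\end{proof}

\section{Difficult Examples}

The three examples in this section come from standard counting arguments. We include them to show what the proof could and could not have achieved. In the last two we use the fact that $\F^n$ has at most $2^{n(m+1)}$ affine subspaces of dimension $m$.

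\subsection{A Coloring with No Large Monochromatic Subspace}
At least one exponential is needed in Theorem \ref{main}.

\begin{theorem}\label{lowerbound}
If $k,r\geq 2$ then $R(k,r)>(2^k-2)(\log_2r)/k$.
\end{theorem}
\begin{proof}
Color $\F^n$ at random. There are fewer than $2^{nk}$ subspaces of dimension $k$, and the non-zero elements of each are monochromatic with probability $r^{2-2^k}$. If $nk\leq(2^k-2)\log_2r$, the expected number of monochromatic ones is less than $1$.
\end{proof}

\subsection{A Coloring with No Large Exactly Matched Subspace}
The older proofs look for a subspace with a monochromatic coset. Each use of this step can reduce the dimension from $n$ to about $\log_2n$. This is why Lemma \ref{match} asks only that a positive fraction of a coset should match.

\begin{theorem}
If $2^m>n(m+1)+1$ then some $2$-coloring of $\F^n$ has no monochromatic affine subspace of dimension $m$.
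\end{theorem}
\begin{proof}
In a random coloring, the expected number of such subspaces is at most $2^{n(m+1)}2^{1-2^m}<1$.
\end{proof}

\subsection{A Structured Function with No Large Strongly Biased Subspace}
The polynomial loss in Theorem \ref{inverse} is necessary, and its exponent must grow with $k$. Sharper results of this kind are in \cite{ct}.

\begin{theorem}
Let $k\geq 2$, and suppose $N:=\sum_{j<k}\binom{m}{j}>n(m+1)+1$. Then there is an $f:\F^n\rightarrow\{1,-1\}$ with $\|f\|_{U^k}=1$ such that $|\E_{t\in C}f(t)|\leq 1-2^{2-k}$ for every affine subspace $C$ of dimension $m$.
\end{theorem}
\begin{proof}
Let $p:\F^n\rightarrow\F$ be a uniformly random polynomial function of degree less than $k$. Its restriction to any such $C$ is a uniformly random polynomial function of degree less than $k$ on $C$, so it is constant with probability $2^{1-N}$. Hence some $p$ is constant on no such $C$. Let $f:=(-1)^p$. Then $\partial_xf=1$ for every $k$-tuple $x$, so $\|f\|_{U^k}=1$. A non-constant polynomial function of degree less than $k$ takes each value on at least a $2^{1-k}$ fraction of its domain, which gives the bound on the mean.
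\end{proof}

In particular, for fixed $k$ and $\epsilon=2^{-k}/k$, the conclusion of Theorem \ref{inverse} requires $n$ to be at least a constant multiple of $m^{k-2}$.

\section{Conclusion}
For two colors, Theorems \ref{main} and \ref{lowerbound} place $R(k,2)$ between a single and a fourfold exponential in $k$, and we do not know where in this range it lies.

We also do not know whether the same kind of bound holds over fields of odd characteristic, or when the $k$ generators must be pairwise disjoint sets, as in Taylor's theorem. In odd characteristic Lemma \ref{basic}(1) fails, and for disjoint unions the matching element found in Lemma \ref{match} may overlap the tuple it matches. Finally, our argument chooses the dimensions with $k$ known in advance and lets the earlier generators change at every stage, so it does not produce an infinite subspace.

\end{document}
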